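# Classical extensions across the Cauchy horizon of dynamical extremal black holes in spherical symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cauchy horizon of asymptotically extremal black holes for the spherically symmetric Einstein–Maxwell–scalar field system, including those constructed by Angelopoulos, Kehle and Unger. We show that the curvature is always locally bounded up to the Cauchy horizon. If the weighted derivative $r^2\partial_r(r\phi)$ of the initial data does not oscillate at infinity, in particular if the scalar data are compactly supported, then the spacetime extends across the whole Cauchy horizon as a solution with a $C^2$ metric. If it does oscillate, which is the generic case in the weighted $C^1$ topology, then the second derivatives of the scalar field blow up. The proof rests on a sharp late-time tail along the event horizon, which we derive from pointwise estimates for the commuted quantities behind the Newman–Penrose and Aretakis conservation laws.

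## 1 Introduction

### 1.1 The Cauchy horizon of extremal black holes: Overview

The Einstein–Maxwell–scalar field system

$$
\mathrm{Ric}_{\alpha\beta}=2\partial_\alpha\phi\,\partial_\beta\phi+2F_{\alpha\gamma}F_\beta{}^{\gamma}-\tfrac12 g_{\alpha\beta}F_{\gamma\delta}F^{\gamma\delta},\qquad dF=d{\star}F=0,\qquad \Box_g\phi=0, \tag{1.1}
$$

in spherical symmetry is a basic model for strong cosmic censorship. A charged black hole that settles down to a *subextremal* Reissner–Nordström solution has a Cauchy horizon $\mathcal{CH}^+$, across which the metric extends continuously (Dafermos [Daf05], Dafermos–Rodnianski [DR05]). Luk and Oh [LO19] proved that there is no $C^2$ extension for generic two-ended data.

The blue-shift behind this singularity degenerates when the black hole is *extremal* in the limit. The numerics of Murata, Reall and Tanahashi [MRT13] suggested that the Cauchy horizon is then more regular. The purpose of this paper is to decide, starting from initial data rather than from assumptions on the event horizon, whether its curvature is bounded and whether it can be crossed by a $C^2$ solution.

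#### 1.1.1 The exterior

Aretakis [Are11] found that a transversal derivative of a linear wave is conserved along the event horizon $\mathcal H^+$ of extremal Reissner–Nordström. Angelopoulos, Aretakis and Gajic [AAG20] showed that this conserved charge determines the linear late-time tail on $\mathcal H^+$.

For the nonlinear system, Angelopoulos, Kehle and Unger [AKU24] constructed a codimension-one family of asymptotically extremal black holes. In [AKU26] they identified it with the local threshold of black hole formation. The argument of [AKU24] uses the $r^p$-weighted estimates of [DR10] without commutation, and it does not give sharp decay rates.

#### 1.1.2 The interior

Gajic [Gaj17] proved that spherically symmetric linear waves are $C^1$ at the extremal Cauchy horizon, and $C^2$ under more precise assumptions on $\mathcal H^+$.

The closest work to ours is that of Gajic and Luk [GL19], who treat the nonlinear problem near timelike infinity $i^+$. Assuming decay along $\mathcal H^+$, they extend the solution in $C^{0,1/2}\cap W^{1,2}_{\rm loc}$. For the system (1.1) they also obtain a Lipschitz bound for $\phi$. They point out that their extensions are not classical solutions. They leave open whether higher derivatives of the scalar field or of the metric blow up for generic data.

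### 1.2 Sketch of the approach

Our starting point is the idea, introduced in [AAG18], of commuting with $r^2\partial_r$. The unknown becomes

$$\Phi=r^2\partial_r\psi,\qquad \psi=r\phi,$$

where $\partial_r$ is taken along outgoing cones. Its limit at null infinity is the conserved Newman–Penrose constant [NP68]. In [AAG18] this gives linear decay rates beyond those of the uncommuted hierarchy.

In Eddington–Finkelstein type null coordinates $(u,v)$, this commutator appears at three boundaries of an extremal black hole:

1. At null infinity, it is $v^2\partial_v$.
2. At the event horizon, its image $u^2\partial_u$ under the Couch–Torrence inversion [CT84] gives the Aretakis charge $H$.
3. At the Cauchy horizon, $v^2\partial_v$ is a regular transversal derivative, as already exploited in [Gaj17, GL19].

We therefore need to bound $v^2\partial_v\psi$ pointwise and to decide when it converges on $\mathcal H^+$. No loss of $v^\epsilon$ can be afforded.

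Unlike [AAG18], we estimate the commuted quantities directly in $L^\infty$. They satisfy transport equations whose sources are small, except where $|u-v|$ is bounded. We control that region by compactness: a failure of the estimate would produce a non-trivial ancient linear wave with no incoming radiation, and a Morawetz estimate excludes this. Such arguments are familiar from elliptic theory, see for instance [Sim97]. The same compactness argument identifies the tail.

In the interior we follow [GL19] in controlling $r$ through the Raychaudhuri equation, and in viewing the conformal factor as a solution of a Klein–Gordon equation. We solve the latter with an explicit Riemann function. Monotonicity then carries the estimates along the whole Cauchy horizon. Finally, we pass from double null coordinates to affine ones, in which the metric gains a derivative.

### 1.3 Summary of the main results

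We normalize the charge by $|e|=1$. *Asymptotically extremal solutions* are defined in Section 2.2. The main requirements are that $\Phi$ is bounded on the initial outgoing cone $\mathcal C$, and that the renormalized Hawking mass tends to $1$ at a rate $\tau^{-2-\eta}$, where $\tau=\min(u,v)$ and $\eta>0$. No smallness is assumed.

Regarding $\Phi|_{\mathcal C}$ as a function of $r$, we set

$$\operatorname{osc}[\Phi]=\limsup_{r\to\infty}\ \sup_{0\le h\le1}|\Phi(r+h)-\Phi(r)|.$$

This vanishes whenever the Newman–Penrose constant $I=\lim_{r\to\infty}\Phi$ exists. We write $Y=(\partial_ur)^{-1}\partial_u$.

#### 1.3.1 Decay statements

**Theorem 1.1 (Late-time asymptotics).** *For every asymptotically extremal solution, the limit $H=\lim_{v\to\infty}Y\psi|_{\mathcal H^+}$ exists. In the exterior, for large $\tau$,*

$$u^2|\partial_u\psi|+v^2|\partial_v\psi|\lesssim1,\qquad |\psi|\lesssim\frac{1+|v-u|}{uv}. \tag{1.2}$$

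*The function $v^2\partial_v\phi|_{\mathcal H^+}$ is bounded. It converges as $v\to\infty$ if and only if $\operatorname{osc}[\Phi]=0$, and its limit is then $H$. If $\Phi\to I$ along $\mathcal C$, then*

$$\tau^2\phi\to I-\frac{H}{r-1}$$

*along every curve of constant $r>1$.*

Theorem 1.1 is proved in Section 5.

#### 1.3.2 Regularity statements

**Theorem 1.2 (Boundedness of curvature).** *For every asymptotically extremal solution, $g$ extends across the whole of $\mathcal{CH}^+$ as a $C^{1,1}_{\rm loc}$ Lorentzian metric, and $\phi$ extends as a locally Lipschitz function. In particular, the curvature is locally bounded up to $\mathcal{CH}^+$.*

**Theorem 1.3 (Classical extensions).** *If $\operatorname{osc}[\Phi]=0$, then the solution extends non-uniquely across the whole of $\mathcal{CH}^+$ as a spherically symmetric solution of (1.1) with*

$$g,F\in C^2,\qquad\phi\in C^1.$$

*The Einstein and Maxwell equations hold pointwise. The wave equation holds in the sense of distributions, and pointwise in its double null form. The transversal derivative $\partial_r\phi|_{\mathcal{CH}^+}$ tends to $H$ at $i^+$.*

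**Theorem 1.4 (Sharpness).** *Suppose that $\operatorname{osc}[\Phi]>0$. Let $X$ be the affine tangent of any outgoing radial null geodesic in the black hole interior. Then $\mathrm{Ric}(X,X)$ has no limit at $\mathcal{CH}^+$, and both $X^2\phi$ and $X(\mathrm{Ric}(X,X))$ are unbounded. In particular, none of these geodesics can be continued in a $C^2$ extension.*

Theorems 1.2–1.4 are proved in Section 7.

### 1.4 Applications

#### 1.4.1 The extremal threshold

We use the following result, stated in our normalization, only to know that our hypotheses are met.

**Theorem ([AKU24, Theorem I and Section 1.2]).** *Prescribe a smooth scalar field on a bifurcate null cone $\mathcal C\cup\underline{\mathcal C}$ whose bifurcation sphere has area radius close to $100$. Assume that*

$$\sup_{\underline{\mathcal C}}\big(|\phi|+|Y\phi|\big)+\sup_{\mathcal C}\big(|\psi|+|\Phi|\big) \tag{1.3}$$

*is sufficiently small. Then there is a value of the initial mass for which the development is the full double null rectangle and contains a black hole. Its renormalized Hawking mass $\varpi$ stays close to $1$ in the exterior, and satisfies $|\varpi-1|\lesssim\tau^{-3+\delta}$ there for a small $\delta>0$.*

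These solutions are asymptotically extremal in our sense. The seminorm $\operatorname{osc}$ is continuous for the norm (1.3), and it does not vanish when $\Phi=\sin r$ for large $r$. Hence it is positive on an open and dense set, and we obtain:

**Corollary 1.5.** *All the threshold solutions of [AKU24] arising from smooth data have locally bounded curvature up to the Cauchy horizon. Those with a Newman–Penrose constant, in particular those with compactly supported scalar data, extend as solutions with a $C^2$ metric. For a set of scalar data that is open and dense in the norm (1.3), the second derivatives of $\phi$ blow up at the Cauchy horizon.*

This answers the question of Gajic and Luk in the moduli space of [AKU24], and it locates the exact order of the blow-up.

#### 1.4.2 Strong cosmic censorship

By Corollary 1.5, every small compactly supported scalar datum gives rise, after tuning one parameter, to a black hole that is $C^2$-extendible as a solution. Thus the curvature singularity of [LO19] is absent on the extremal threshold. This does not contradict strong cosmic censorship, because the threshold has codimension one.

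**Remark 1.1.** The generic blow-up in Corollary 1.5 is caused by the tails of the data at infinity. For compactly supported data, we do not decide whether the metric is more regular than $C^2$.

### 1.5 Outline

Section 2 contains the equations and the assumptions. In Section 3 we control the exterior geometry and derive the conservation laws. The commutator estimates are proved in Section 4, and the asymptotics in Section 5. The interior is treated in Section 6, and the extensions are constructed in Section 7.

## 2 Preliminaries

Implicit constants may depend on the solution.

### 2.1 The equations

In any double null coordinates we write

$$g=-\Omega^2du\,dv+r^2g_{\mathbb S^2},\qquad F=\frac{e\,\Omega^2}{2r^2}\,du\wedge dv,\qquad \nu=\partial_ur,\qquad\lambda=\partial_vr.$$

We also set $\theta=r\partial_v\phi$ and $\zeta=r\partial_u\phi$. For $|e|=1$, the system (1.1) reduces to the wave equations

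$$\partial_u(r\lambda)=\partial_v(r\nu)=\tfrac14\Omega^2(r^{-2}-1), \tag{2.1}$$

$$\partial_u\partial_v\log\Omega^2=\Omega^2\Big(\frac1{2r^2}-\frac1{r^4}\Big)+\frac{2(\nu\lambda-\theta\zeta)}{r^2}, \tag{2.2}$$

$$\partial_u\theta=-\frac{\lambda\zeta}r,\qquad\partial_v\zeta=-\frac{\nu\theta}r, \tag{2.3}$$

and the Raychaudhuri equations

$$\partial_u\Big(\frac\nu{\Omega^2}\Big)=-\frac{\zeta^2}{r\Omega^2},\qquad\partial_v\Big(\frac\lambda{\Omega^2}\Big)=-\frac{\theta^2}{r\Omega^2}. \tag{2.4}$$

Let $D(r)=(1-r^{-1})^2$. We define $\mu$, the renormalized Hawking mass $\varpi$, and the functions $\kappa,\beta$ by

$$1-\mu=-\frac{4\nu\lambda}{\Omega^2}=D(r)+\frac{2(1-\varpi)}r,\qquad\kappa=-\frac{\Omega^2}{4\nu},\qquad\beta=D'(r)+\frac{2(\varpi-1)}{r^2}.$$

The equations above imply the standard identities

$$\lambda=\kappa(1-\mu),\qquad\partial_u\partial_vr=\kappa\nu\beta,\qquad Y\log\kappa=r(Y\phi)^2, \tag{2.5}$$

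$$Y\varpi=\tfrac12r^2(1-\mu)(Y\phi)^2,\qquad\partial_v\varpi=\frac{\theta^2}{2\kappa}. \tag{2.6}$$

For $\psi=r\phi$ they give

$$\partial_u\partial_v\psi=-W\psi,\qquad W=-\frac{\kappa\nu\beta}{r}, \tag{2.7}$$

$$\partial_v(Y\psi)=-\kappa\beta\,(Y\psi-\phi). \tag{2.8}$$

### 2.2 Assumptions on the spacetime

Consider a smooth solution of (2.1)–(2.4), with $r>0$, in null coordinates $(U,v)\in[U_-,U_+]\times[1,\infty)$, where $U_-<0<U_+$. Put

$$\mathcal C=\{U=U_-\},\qquad\mathcal H^+=\{U=0\},\qquad R=r(U_-,1),\qquad\Gamma=\{r=R\}.$$

The *exterior* is $\{U\le0\}$ and the *interior* is $\{U>0\}$. The Cauchy horizon is the ideal boundary $\mathcal{CH}^+=\{v=\infty,\ 0<U<U_+\}$.

**Definition 2.1.** The solution is *asymptotically extremal* if the following hold.

- **(A1)** $\nu<0$ everywhere, $r\to\infty$ along each outgoing ray with $U<0$, and $r<R$ on $\mathcal H^+$.
- **(A2)** $\Phi=r^2\lambda^{-1}\partial_v\psi$ is bounded on $\mathcal C$.
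- **(A3)** $\Gamma$ has infinite proper length. In the exterior, $|\varpi|\le R/4$ and $|\varpi-1|\lesssim\tau^{-2-\eta}$ for some $\eta\in(0,1)$.

In (A3), $\tau\ge1$ is proper time along $\Gamma$. It is extended to be constant on outgoing rays in $\{r\ge R\}$ and on ingoing rays in $\{r\le R\}$.

By (A1) and (2.4), we have $\lambda>0$ for $U<0$ and $\lambda\ge0$ on $\mathcal H^+$. So $\Gamma$ is a timelike curve that meets each null ray of $\{U<0\}$ exactly once. Moreover, $r$ has a positive lower bound in the exterior.

### 2.3 Coordinates in the exterior

We normalize $v$ by $\kappa=1$ on $\Gamma$, keeping $v=1$ on the initial ingoing cone. On $\{U<0\}$ we define the retarded time $u$ by $u=v$ on $\Gamma$. Then $\lambda=-\nu=1-\mu$ on $\Gamma$. The region $\{U<0\}$ becomes $[1,\infty)^2$, with $\mathcal C=\{u=1\}$ and $\mathcal H^+=\{u=\infty\}$.

Proper time on $\Gamma$ is comparable to $v$, so from now on we take

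$$\tau=\min(u,v),\qquad x=v-u,\qquad\langle x\rangle=1+|x|.$$

Extremal Reissner–Nordström corresponds to $r=\bar r(x)$, where $\bar r'=D(\bar r)$ and $\bar r(0)=R$. We have $\bar r>1$. Also $\bar r/x\to1$ as $x\to\infty$, and $|x|(\bar r-1)\to1$ as $x\to-\infty$. Writing $\bar D=D(\bar r)$, the background potential is

$$\bar W(x)=\frac{\bar D\,D'(\bar r)}{\bar r}=\frac{2(\bar r-1)^3}{\bar r^6}\lesssim\langle x\rangle^{-3}.$$

## 3 Limits at null infinity and at the event horizon

### 3.1 The region $r\ge R$ and the Newman–Penrose quantity

**Lemma 3.1.** *For $v\ge u$, both $\log(\lambda/D(r))$ and $\log(-\nu/D(r))$ are $O(u^{-2-\eta})$. In particular, $\kappa\sim1$, $r\sim\langle x\rangle$ and $|W|\lesssim\langle x\rangle^{-3}$ there. Moreover, $\lambda(1,v)\to1$ as $v\to\infty$.*

*Proof.* In this region $1-\mu$ and $D(r)$ lie in $[\frac12,2]$. Hence

$$\frac\beta{1-\mu}=\frac{D'}{D}+O(u^{-2-\eta}r^{-2}).$$

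By (2.5),

$$\partial_v\log(-\nu)=\frac{\lambda\beta}{1-\mu},\qquad \partial_u\log\lambda=\frac{\nu\beta}{1-\mu}.$$

The first claim follows by integrating from $\Gamma$, with $r$ as the variable of integration. On $u=1$ the error in $\log(\lambda/D)$ is bounded by a multiple of

$$v^{-2-\eta}+\int_1^vu^{-2-\eta}\langle v-u\rangle^{-2}\,du,$$

which tends to zero. ∎

Let $A(v)=v^2\partial_v\psi(1,v)$. By Lemma 3.1 and (A2), $A$ is bounded and $A=\Phi+o(1)$ along $\mathcal C$. Furthermore, $\operatorname{osc}[\Phi]=0$ if and only if $A(t+v)-A(t)\to0$ as $t\to\infty$, locally uniformly in $v$.

**Lemma 3.2 (Newman–Penrose conservation law).** *Fix $t_*\ge1$. On $\{u\le t_*,\ v\ge u\}$, the functions $\psi$ and $\partial_u\psi$ are bounded, and*

$$v^2\partial_v\psi(u,v)=A(v)+O_{t_*}(v^{-1}). \tag{3.1}$$

*Moreover, $\phi$ is bounded on the whole of $\Gamma$.*

*Proof.* By (A2), $\psi$ is bounded on $\mathcal C$. Integrate (2.7) in both variables. Since $\int_u^\infty|W|\,dv\lesssim1$, Grönwall's inequality in $u$ bounds $\psi$. Integrating (2.7) in one variable then bounds $\partial_u\psi$ and gives (3.1).

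In particular $\phi\to0$ along outgoing rays. By Cauchy–Schwarz and (2.6),

$$|\phi(t,t)|^2\lesssim\int_t^\infty\theta^2(t,v)\,dv\lesssim1.\qquad∎$$

### 3.2 The region $r\le R$ and the Aretakis charge

**Proposition 3.3.** *There exists $t_1$ such that, for $u\ge v\ge t_1$, we have $|\phi|+|Y\phi|\lesssim1$ and*

$$\kappa=1+O(v^{-\eta}),\qquad-\nu=\bar D\,(1+O(v^{-\eta})),$$

$$r-1=(\bar r-1)(1+O(v^{-\eta}))+O(v^{-1-\eta}).$$

*On $\mathcal H^+$, we have $r-1=O(v^{-1-\eta})$, $\beta=O(v^{-1-\eta})$, and $Y\psi=H+O(v^{-\eta})$ for a constant $H$. Finally,*

$$\limsup_{u\to\infty}|u^2\partial_u\psi(u,v)+H|\lesssim v^{-\eta}. \tag{3.2}$$

*Proof.* **Step 1: comparison along outgoing rays.** By (2.5), $0<\kappa\le1$ for $u\ge v$. Define

$$\xi=\int_v^u\kappa(u,v')\,dv',\qquad\tilde r=\bar r(-\xi),\qquad p=\kappa D'(\tilde r)\ge0.$$

Then $\partial_v\tilde r=\kappa D(\tilde r)$. The difference $z=r-\tilde r$ vanishes at $v=u$ and satisfies

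$$\partial_vz=pz+O(z^2+v^{-2-\eta}).$$

We integrate towards the past, so that the term $pz$ has a favourable sign:

$$|z(u,v)|\lesssim\int_v^u(z^2+v'^{-2-\eta})\,dv'.$$

A continuity argument gives $|z|\lesssim v^{-1-\eta}$ for $v\ge t_0$, with $t_0$ large and independent of $u$. Therefore

$$\kappa\beta=p+O(v^{-1-\eta}). \tag{3.3}$$

Since $\partial_v\log(-\nu/D(\tilde r))=\kappa\beta-p$, integration from $\Gamma$ gives

$$-\nu=D(\tilde r)(1+O(v^{-\eta})).$$

**Step 2: the transversal derivative.** For $t_0\le t_1<T$, let $K$ be the supremum of $|Y\phi|$ on $\{t_1\le v\le T,\ u\ge v\}$. It is finite because the solution is smooth up to $\mathcal H^+$. In this step the implicit constants do not depend on $t_1$ or $T$.

We have $r^2(1-\mu)=(r-1)^2+O(v^{-2-\eta})$. So (2.6) and (A3) give, on each ingoing segment from $\Gamma$ to $\mathcal H^+$,

$$\int(r-1)^2(Y\phi)^2\,dr\lesssim v^{-2-\eta}(1+K^2).$$

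Use this where $|r-1|\ge v^{-(2+\eta)/3}$, and use $|Y\phi|\le K$ elsewhere. Since $(2+\eta)/3\ge\eta$, we obtain

$$\int(Y\phi)^2\,dr\lesssim v^{-\eta}(1+K^2). \tag{3.4}$$

By Lemma 3.2, it follows that $|\phi|\lesssim1+t_1^{-\eta/2}K$.

Now solve (2.8) by variation of constants. The error in (3.3) is integrable, and $\int^v p\,e^{-\int_{v'}^vp}\,dv'\le1$. Hence $|Y\psi|\lesssim K_1+\sup|\phi|$, where $K_1=\sup_{u\ge t_1}|Y\psi(u,t_1)|$. As $rY\phi=Y\psi-\phi$, we get

$$K\lesssim1+K_1+t_1^{-\eta/2}K.$$

For $t_1$ large, this bounds $K$ independently of $T$.

**Step 3: conclusion.** By (2.5) and (3.4), $\kappa=1+O(v^{-\eta})$. Hence $\xi=|x|(1+O(v^{-\eta}))$ and, after enlarging $t_1$,

$$\tilde r-1=(\bar r-1)(1+O(v^{-\eta})).$$

This gives the estimates for $r$ and $\nu$. Letting $u\to\infty$ gives the bounds for $r-1$ and $\beta$ on $\mathcal H^+$. By (2.8), $\partial_v(Y\psi)=O(v^{-1-\eta})$ there, which defines $H$. Finally, (3.2) follows from $\partial_u\psi=\nu Y\psi$ and the fact that $u^2\bar D\to1$ at fixed $v$. ∎

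Lemma 3.1 and Proposition 3.3 imply that, for $\tau\ge t_1$,

$$|W|\lesssim\langle x\rangle^{-3}+\mathbf 1_{\{u\ge v\}}\,v^{-1-\eta}\langle x\rangle^{-2}. \tag{3.5}$$

They also imply that, locally uniformly in $(u,v)\in\mathbb R^2$ as $t\to\infty$,

$$r(t+u,t+v)\to\bar r(v-u),\qquad W(t+u,t+v)\to\bar W(v-u). \tag{3.6}$$

## 4 Commutator estimates for $\psi$

For $T\ge t_1$ we define

$$N(T)=\sup_{t_1\le\tau\le T}\Big(u^2|\partial_u\psi|+v^2|\partial_v\psi|+\frac{uv}{\langle x\rangle}|\psi|\Big).$$

Note that $uv/\langle x\rangle\le\tau^2$. So $N(T)$ is finite for each $T$, by Lemma 3.2, Proposition 3.3 and smoothness up to $\mathcal H^+$. In this section we show that $N$ is bounded.

### 4.1 The weighted source terms

**Lemma 4.1.** *Let $k=\langle x\rangle|W|/(uv)$. For $L\ge1$ and $u,v\ge t_*\ge t_1$,*

$$u^2\int_{\substack{v'\ge t_*\\|v'-u|\ge L}}k(u,v')\,dv'+v^2\int_{\substack{u'\ge t_*\\|v-u'|\ge L}}k(u',v)\,du'\lesssim L^{-1}+t_*^{-1/2},$$

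*with a constant independent of $L$ and $t_*$.*

*Proof.* By (3.5), the first integrand, including the factor $u^2$, is at most a multiple of

$$\frac u{v'}\Big(\langle v'-u\rangle^{-2}+\mathbf 1_{\{v'\le u\}}\,v'^{-1-\eta}\langle v'-u\rangle^{-1}\Big).$$

The range $v'\ge u/2$ contributes $O(L^{-1}+u^{-1-\eta}\log(2+u))$. On $t_*\le v'\le u/2$ the integrand is $O((uv')^{-1}+v'^{-2-\eta})$, which contributes $O(u^{-1}\log(2+u)+t_*^{-1})$.

In the second integral, the first term of (3.5) is treated symmetrically. The second term contributes at most a multiple of

$$v^{-\eta}\int_v^\infty\frac{du'}{u'\langle u'-v\rangle}\lesssim v^{-1-\eta}\log(2+v).\qquad∎$$

### 4.2 A Liouville theorem

**Lemma 4.2.** *Let $f$ be a $C^1$ function on $\{(u,v)\in\mathbb R^2:\tau\le s_0\}$. Assume that $|f|\lesssim\langle x\rangle$ and*

$$\partial_uf=-\int_{-\infty}^v\bar Wf\,dv',\qquad\partial_vf=-\int_{-\infty}^u\bar Wf\,du'. \tag{4.1}$$

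*Then $f=0$.*

*Proof.* The set $\Sigma_s=\{\tau=s\}$ consists of two null rays issuing from $x=0$. By (4.1), the derivative of $f$ along them is $O(\langle x\rangle^{-1})$. Hence $|f|\lesssim\langle x\rangle^{1/2}$. Inserting this into (4.1) improves the tangential derivative to $O(\langle x\rangle^{-3/2})$. So $f$ is bounded.

Put $\bar\theta=\bar r\,\partial_v(f/\bar r)$ and $\bar\zeta=\bar r\,\partial_u(f/\bar r)$. We have shown that $|\bar\theta|\lesssim\langle x\rangle^{-1}$ for $x\ge0$, and $|\bar\zeta|\lesssim\langle x\rangle^{-1}$ for $x\le0$.

From $\partial_u\partial_vf=-\bar Wf$ we get

$$\partial_u\bar\theta=-\bar D\bar\zeta/\bar r,\qquad \partial_v\bar\zeta=\bar D\bar\theta/\bar r.$$

This gives the Morawetz inequality

$$\partial_u\big((2-\bar r^{-3})\bar\theta^2\big)+\partial_v\big((2+\bar r^{-3})\bar\zeta^2\big)=-\frac{\bar D}{\bar r^4}\big(3\bar\theta^2+3\bar\zeta^2-4\bar\theta\bar\zeta\big)\le-\frac{\bar D}{\bar r^4}(\bar\theta^2+\bar\zeta^2).$$

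Define

$$E(s)=\int_s^\infty(2-\bar r^{-3})\bar\theta^2(s,v)\,dv+\int_s^\infty(2+\bar r^{-3})\bar\zeta^2(u,s)\,du,$$

$$B(s)=\int_{\Sigma_s}\bar D\bar r^{-4}(\bar\theta^2+\bar\zeta^2)\,dx.$$

Integrate the Morawetz inequality over $\{s_1\le\tau\le s_2,\ u,v\le K\}$. Drop the non-negative fluxes through $u=K$ and $v=K$, and let $K\to\infty$. The result is

$$E(s_2)+\int_{s_1}^{s_2}B\,ds\le E(s_1).$$

The pointwise bounds show that $E$ is bounded, so $B$ is integrable on $(-\infty,s_0]$. They also show that $E(s)\le C_LB(s)+C/L$ for every $L\geq1$. Therefore $\liminf_{s\to-\infty}E(s)=0$.

Since $E$ is non-increasing, it vanishes identically. Thus $f/\bar r$ is constant on each $\Sigma_s$. The constant is zero, because $f$ is bounded and $\bar r\to\infty$. ∎

### 4.3 Limits of time translates

**Lemma 4.3.** *Let $t_n\to\infty$ and $c_n>0$, and put*

$$\psi_n(u,v)=c_nt_n^2\,\psi(t_n+u,t_n+v).$$

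*Assume one of the following.*

- *(a) $c_n=1$ and $N$ is bounded. In this case let $\mathcal U=\mathbb R^2$.*
- *(b) $c_n\to0$ and $c_nN(t_n)\le1$. In this case let $\mathcal U=\{\tau\le0\}$.*

*Then a subsequence of $\psi_n$ converges locally uniformly on $\mathcal U$ to a function $f$ with $|f|\lesssim\langle x\rangle$. Along it, locally uniformly,*

$$\partial_u\psi_n+c_nH\to-\int_{-\infty}^v\bar Wf\,dv', \tag{4.2}$$

$$\partial_v\psi_n-c_nA(t_n+v)\to-\int_{-\infty}^u\bar Wf\,du'. \tag{4.3}$$

*In case (a), (4.3) also holds on $\mathcal H^+$, that is, with $u=\infty$.*

*Proof.* The definition of $N$ and the Arzelà–Ascoli theorem give $f$ and its bound. Fix $t_*$ and $L$. By (2.7),

$$\partial_u\psi_n(u,v)=c_nt_n^2\,\partial_u\psi(t_n+u,t_*)-c_nt_n^2\int_{t_*}^{t_n+v}(W\psi)(t_n+u,v')\,dv'.$$

By (3.2), the first term equals $c_n(-H+O(t_*^{-\eta})+o(1))$ as $n\to\infty$.

By (3.6), the part of the integral term with $|x|\le L$ converges to the corresponding part of the right-hand side of (4.2). The remaining part is $O(L^{-1}+t_*^{-1/2})$ by Lemma 4.1. Letting $n\to\infty$, and then $L,t_*\to\infty$, proves (4.2).

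The proof of (4.3) is the same, with (3.1) in place of (3.2). It applies to $u=\infty$ because Lemma 4.1 covers the entire ingoing ray. ∎

### 4.4 Boundedness of the commuted quantities

**Proposition 4.4.** *The function $N$ is bounded.*

*Proof.* Let

$$P_L(T)=\sup\{\tau^2|\psi|:\ |x|\le L,\ t_1\le\tau\le T\}.$$

For $t_*\le\tau\le T$, integrate (2.7) from $v=t_*$ and from $u=t_*$. Lemma 4.1 gives

$$u^2|\partial_u\psi|+v^2|\partial_v\psi|\le2N(t_*)+C(L^{-1}+t_*^{-1/2})N(T)+C_LP_L(T).$$

Next integrate $\psi$ along $\{\tau=\text{const}\}$, starting from $\Gamma$. Since $|u^{-1}-v^{-1}|=|x|/(uv)$, the term $uv|\psi|/\langle x\rangle$ obeys a bound of the same form. We fix $L$ and $t_*$ large and absorb the term containing $N(T)$:

$$N(T)\le CN(t_*)+C_LP_L(T).$$

Suppose that $N(T_n)\to\infty$. Then there are $c>0$ and points $(u_n,v_n)$ with $|v_n-u_n|\le L$ such that

$$t_n:=\min(u_n,v_n)\le T_n,\qquad t_n^2|\psi(u_n,v_n)|\ge cN(T_n).$$

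Necessarily $t_n\to\infty$. Apply Lemma 4.3(b) with $c_n=1/N(T_n)$. The limit $f$ is $C^1$ and satisfies (4.1). It is non-zero at some point with $\tau=0$ and $|x|\le L$. This contradicts Lemma 4.2. ∎

## 5 Late-time asymptotics and their sharpness

**Proposition 5.1.** *If $\operatorname{osc}[\Phi]=0$, then $v^2\partial_v\psi|_{\mathcal H^+}\to H$. If moreover $\Phi\to I$, then $\tau^2\phi\to I-H/(r-1)$ along curves of constant $r>1$.*

*Proof.* Let $t_n\to\infty$. Along a subsequence, $A(t_n+v)$ converges locally uniformly to a constant $I$, and Lemma 4.3(a) applies. The limit $f$ satisfies

$$\partial_uf=-H-\int_{-\infty}^v\bar Wf\,dv',\qquad\partial_vf=I-\int_{-\infty}^u\bar Wf\,du'. \tag{5.1}$$

Consider the static solution

$$\chi(x)=\bar r\Big(I-\frac H{\bar r-1}\Big).$$

It satisfies

$$\chi'=I\bar D+H\bar r^{-2},\qquad\chi''=\bar W\chi,\qquad|\chi|\lesssim\langle x\rangle.$$

Since $\chi'(-\infty)=H$ and $\chi'(\infty)=I$, it also solves (5.1). Lemma 4.2, applied to $f-\chi$, shows that $f=\chi$. By (4.3) with $u=\infty$,

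$$t_n^2\,\partial_v\psi|_{\mathcal H^+}(t_n)\to I-\int_{\mathbb R}\bar W\chi\,dx=I-(I-H)=H.$$

This limit does not depend on the subsequence. If $\Phi\to I$, then neither does $f$, and the second claim follows from $f=\chi$ and (3.6). ∎

**Proposition 5.2.** *If $v^2\partial_v\psi|_{\mathcal H^+}$ converges, then $\operatorname{osc}[\Phi]=0$.*

*Proof.* Call the limit $c$. Let $t_n\to\infty$ and apply Lemma 4.3(a). By (4.3) with $u=\infty$, $A(t_n+v)$ converges locally uniformly to

$$A_\infty(v)=c+\int_{\mathbb R}(\bar Wf)(u',v)\,du'.$$

It suffices to show that $A_\infty$ is constant. We have

$$\partial_uf=-H-\int_{-\infty}^v\bar Wf\,dv',\qquad\partial_vf=c+\int_u^\infty\bar Wf\,du'. \tag{5.2}$$

Both integrals involve only points with $x'\le x$, and both are bounded.

Fix $h$ and let $\delta f=f(\cdot+h,\cdot+h)-f$. Then $\delta f$ is bounded, and it satisfies (5.2) with $H=c=0$. So its first derivatives are $O(\langle x\rangle^{-2})$ for $x\le0$. Consequently the function

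$$m(x)=\sup_{v-u=x}|\delta^2f|$$

is bounded and tends to zero as $x\to-\infty$. Integrating the equation for $\partial_u\delta^2f$ from $u=\infty$ gives

$$m(x)\le\int_{-\infty}^x(x-x')\,\bar W(x')\,m(x')\,dx'.$$

Since $\langle x\rangle\bar W$ is integrable, Grönwall's inequality yields $m=0$.

Hence $f(u+jh,v+jh)=f+j\,\delta f$ for all integers $j$. The left-hand side is bounded in $j$, so $\delta f=0$. As $h$ was arbitrary, $f$ depends only on $x$, and $A_\infty$ is constant. ∎

*Proof of Theorem 1.1.* The charge $H$ exists by Proposition 3.3, and (1.2) is Proposition 4.4. On $\mathcal H^+$ we have

$$r\to1,\qquad \phi=O(v^{-1}),\qquad \lambda=\kappa(1-\mu)=O(v^{-2-\eta}).$$

Thus $v^2\partial_v\phi-v^2\partial_v\psi\to0$ there. The remaining claims follow from Propositions 5.1 and 5.2. ∎

## 6 Estimates in the interior

### 6.1 Coordinates in the interior

We return to a coordinate $U$ that is regular at $\mathcal H^+$. On $\mathcal H^+$, the function $\partial_v\log(-\nu)=\kappa\beta$ is integrable. After rescaling $U$ we may therefore assume that $\nu\to-1$ along $\mathcal H^+$. Then $\Omega^2=-4\kappa\nu\to4$.

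Define

$$\sigma=1+\frac14\int_1^v\Omega^2(0,v')\,dv',\qquad V=-\frac1\sigma\in[-1,0).$$

Thus $\partial_V=(1+o(1))\,v^2\partial_v$ and $\mathcal{CH}^+=\{V=0\}$.

In the coordinates $(U,\sigma)$ we have $\Omega^2=4$ on $\mathcal H^+$. There, (2.4) and Theorem 1.1 give $\partial_\sigma^2r=O(\sigma^{-4})$. Since $r\to1$, it follows that $\partial_\sigma r=O(\sigma^{-3})$ and $r-1=O(\sigma^{-2})$. Then (2.1) gives $\nu=-1+O(\sigma^{-1})$.

**From now on, $\Omega^2,\nu,\lambda,\theta,\zeta$ refer to the coordinates $(U,V)$.** On $U=0$ we have

$$\Omega^2=\frac4{V^2},\quad0\le1-r\lesssim V^2,\quad0\le\lambda\lesssim|V|,\quad|\nu+1|\lesssim|V|,\quad|\theta|\lesssim1. \tag{6.1}$$

By Theorem 1.1, $\theta(0,V)$ converges as $V\to0$ if and only if $\operatorname{osc}[\Phi]=0$, and its limit is then $H$.

We compare the metric with that of two-dimensional anti-de Sitter space by writing

$$s=U-V=U+|V|,\qquad\Omega^2=\frac{4e^\omega}{s^2}.$$

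Then $\omega=0$ on $U=0$. We reparametrize $U$ so that also $\omega=0$ on $V=-1$ for small $U$. This change has derivative $1$ at $U=0$, so it preserves (6.1).

### 6.2 Monotonicity

The signs in the next lemma are those of Kommemi's argument for the absence of trapped surfaces, as recalled in [GL19, AKU24].

**Lemma 6.1.** *In the interior, $r<1$, $r$ has a positive lower bound, $\lambda>0$, and $r\lambda$ increases in $U$. Moreover,*

$$|\nu|+|\zeta|\lesssim1,\qquad|\theta|\lesssim1+\lambda.$$

*Proof.* Since $\nu<0$ and $r\le1$ on $\mathcal H^+$, we have $r<1$. By (2.1), $r\lambda$ increases in $U$ and $r|\nu|$ decreases in $V$. Hence $\lambda>0$, $r\ge r(U_+,-1)$ and $|\nu|\lesssim1$.

Let $\zeta_*(V)=\sup_{0\le U\le U_+}|\zeta(U,V)|$. By (2.3) and the monotonicity of $r\lambda$,

$$|\theta(U,V)|\lesssim1+\lambda(U,V)\,\zeta_*(V),$$

$$\zeta_*(V)\lesssim1+\int_{-1}^V\lambda(U_+,V')\,\zeta_*(V')\,dV'.$$

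Since $\int_{-1}^0\lambda(U_+,V)\,dV\le1$, Grönwall's inequality completes the proof. ∎

### 6.3 The region near timelike infinity

**Proposition 6.2.** *There exists $U_0>0$ such that, on $[0,U_0]\times[-1,0)$,*

$$|\omega|\lesssim U,\qquad|\lambda|+|\theta|\lesssim1,\qquad|\partial_V\omega|\lesssim1+\log(s/|V|).$$

*For each $U\in(0,U_0]$, the functions $r$, $\omega$ and $\lambda$ converge as $V\to0$, and the limit of $r\lambda$ is $1+O(U)$.*

*Proof.* Make the bootstrap assumption $|\omega|\le U^{1/2}$ on $[0,U_0]\times[-1,V_1]$, with $U_0\le1$. It holds for $V_1=-1$. The constants below do not depend on $U_0$ or $V_1$.

Integrating the first equation in (2.4) gives

$$\nu=\frac{e^\omega}{s^2}\Big(\nu(0,V)V^2-\int_0^U\frac{\zeta^2s^2e^{-\omega}}r\,dU'\Big)=e^\omega\nu(0,V)\frac{V^2}{s^2}+O(s). \tag{6.2}$$

We will use the identities

$$\int_0^U\frac{V^2}{s^2}\,dU'=\frac{U|V|}s,\qquad\int_0^U\frac{2U'|V|}{s^3}\,dU'=\frac{U^2}{s^2}. \tag{6.3}$$

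The first shows that $1-r\lesssim U|V|/s+s^2$. By (2.1), we then have $\partial_U(r\lambda)\lesssim U|V|/s^3+1$. The second identity gives $\lambda\lesssim1$, and Lemma 6.1 gives $|\theta|\lesssim1$.

Equation (2.2) can be written as $\partial_U\partial_V\omega+2s^{-2}\omega=S$, where

$$S=-\frac2{s^2}(e^\omega-1-\omega)+\frac{4e^\omega}{s^2}\Big(\frac12+\frac1{2r^2}-\frac1{r^4}\Big)+\frac{2(\nu\lambda-\theta\zeta)}{r^2}.$$

The bracket in the second term vanishes at $r=1$. Hence $|S|\lesssim U/s^2+1$. The function $\omega$ vanishes on both initial rays, so Lemma A.1 yields

$$|\omega|\le\int_0^U\!\!\int_{-1}^V|S|\,dV'dU'\lesssim\int_0^U\!\!\int_{-1}^0\Big(\frac{U'}{(U'-V')^2}+1\Big)dV'dU'\le2U.$$

For $U_0$ small, this improves the bootstrap assumption to $|\omega|\le\frac12U^{1/2}$. The function $\omega/U^{1/2}$ is continuous, so the estimates hold for all $V<0$.

We now have $|\partial_U\partial_V\omega|\lesssim U/s^2+1$. Integration in $U$ gives the bound for $\partial_V\omega$, which is integrable in $V$. So $\omega$ and $r$ converge as $V\to0$.

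Finally, insert $|\omega|\lesssim U$ and (6.1) into (6.2). We obtain in turn

$$\nu=-\frac{V^2}{s^2}+O(s),\qquad1-r=\frac{U|V|}s+O(s^2),\qquad\partial_U(r\lambda)=\frac{2U|V|}{s^3}+b,$$

with $b$ bounded. By (2.1), $b(U,V)$ converges as $V\to0$ for each $U>0$. Since

$$r\lambda=(r\lambda)(0,V)+\frac{U^2}{s^2}+\int_0^Ub\,dU',$$

the last claim follows by dominated convergence. ∎

### 6.4 The whole Cauchy horizon

**Proposition 6.3.** *The function $\theta$ is bounded in the interior. The functions*

$$r,\quad\phi,\quad\log\Omega^2,\quad\nu,\quad\zeta,\quad\partial_U\log\Omega^2,\quad\lambda,\quad\theta-\theta(0,V)$$

*extend continuously to $\mathcal{CH}^+$. On $\mathcal{CH}^+$ we have $\lambda>0$, and the last function in the list is $O(U)$.*

*Proof.* Let $U_1>0$ be small. By Proposition 6.2, $\lambda(U_1,\cdot)$ has a positive lower bound. By Lemma 6.1 the same holds on $[U_1,U_+]\times[-1,0)$, and hence $|\theta|\lesssim\lambda$ there.

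By (2.4),

$$\partial_V\log(\lambda/\Omega^2)=-\frac{\theta^2}{r\lambda}=O(\lambda).$$

Since $\int\lambda\,dV\le1$, we obtain $\Omega^2\sim\lambda$. Then (2.1) gives $\partial_U(r\lambda)\lesssim r\lambda$, so $\lambda$ is bounded.

The right-hand sides of (2.1)–(2.3) are therefore bounded on $\{U\ge U_1\}$. It follows that $r,\phi,\nu,\zeta$ and $\partial_U\log\Omega^2$ converge uniformly there as $V\to0$. The functions $\log\Omega^2$ and $\lambda$ converge on $U=U_1$. Integrating in $U$, we see that they too converge uniformly on $\{U\ge U_1\}$.

Finally, $U_1$ was arbitrarily small, and

$$\theta-\theta(0,V)=-\int_0^U\frac{\lambda\zeta}{r}\,dU'.$$

The integrand is bounded in the whole interior, so dominated convergence applies. ∎

## 7 Extensions across the Cauchy horizon

Fix $U_1\in(0,U_+)$. We reparametrize $V$ once more, so that $\Omega^2=1$ on $U=U_1$, keeping $\mathcal{CH}^+=\{V=0\}$. By Proposition 6.3, this change has a positive continuous derivative up to $V=0$. It preserves the boundedness and continuity of the quantities listed there, and the existence or non-existence of a limit for $\theta$.

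With $w=(r,\phi,\log\Omega^2)$, equations (2.1)–(2.3) take the form

$$\partial_U\partial_Vw=\mathcal F(w,\partial_Uw,\partial_Vw). \tag{7.1}$$

Here $\mathcal F$ is smooth, and it is affine in each of its last two arguments.

Near a segment of $\mathcal{CH}^+$, let $\mathscr K$ be the algebra of functions $f$ such that $\partial_U^kf$ and $\partial_U^k\partial_Vf$ are continuous for all $k\ge0$. Let $\mathscr K_b$ be the larger algebra in which the functions $\partial_U^k\partial_Vf$ are only required to be locally bounded.

### 7.1 Regularity in affine coordinates

**Lemma 7.1.** *Up to $\mathcal{CH}^+$, we have $w\in\mathscr K_b$. If $\operatorname{osc}[\Phi]=0$, then $w\in\mathscr K$.*

*Proof.* We have $\partial_V\log\Omega^2=0$ on $U=U_1$. By (2.2) and Proposition 6.3, the functions $w$ and $\partial_Uw$ are continuous, and $\partial_Vw$ is locally bounded. If $\operatorname{osc}[\Phi]=0$, then $\partial_Vw$ is continuous as well.

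We proceed by induction on $k$. The identity $\partial_U^k\partial_Vw=\partial_U^{k-1}\mathcal F$ controls $\partial_U^k\partial_Vw$ in terms of quantities already controlled. The identity $\partial_V\partial_U^{k+1}w=\partial_U^k\mathcal F$ is then a linear ODE in $V$ for $\partial_U^{k+1}w$, with locally bounded coefficients. Hence $\partial_U^{k+1}w$ extends continuously. ∎

Now introduce the affine parameter along outgoing rays,

$$\rho=\int_0^V\Omega^2(U,V')\,dV',\qquad G=\partial_U\rho.$$

The map $(U,V)\mapsto(U,\rho)$ is a $C^1$ diffeomorphism up to $\mathcal{CH}^+$, and it is smooth for $V<0$. In the new coordinates,

$$g=-dU\,d\rho+G\,dU^2+r^2g_{\mathbb S^2},\qquad F=\frac e{2r^2}\,dU\wedge d\rho. \tag{7.2}$$

**Lemma 7.2.** *Suppose that (2.4) holds for $V\ne0$. If $w\in\mathscr K$, then $G$ and $r$ are $C^2$ functions of $(U,\rho)$. If $w\in\mathscr K_b$, then they are $C^{1,1}_{\rm loc}$.*

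*Proof.* The coordinate vector fields of $(U,\rho)$ are

$$X=\Omega^{-2}\partial_V,\qquad Z=\partial_U-GX.$$

Let $w\in\mathscr K$. Then $G=\int_0^V\partial_U\Omega^2\,dV'$ belongs to $\mathscr K$.

If $f$ and $Xf$ belong to $\mathscr K$, then so does $Zf=\partial_Uf-G\,Xf$. Both $Xf$ and $Zf$ are then $C^1$, so $f$ is a $C^2$ function of $(U,\rho)$.

This applies to $f=G$, because $XG=\partial_U\log\Omega^2$. It applies to $f=r$, because $Xr=\lambda/\Omega^2$ and, by (2.4),

$$\partial_V(Xr)=-r\,\Omega^{-2}(\partial_V\phi)^2.$$

The argument for $\mathscr K_b$ is the same, with "locally Lipschitz" in place of "$C^1$". ∎

### 7.2 Proofs of the regularity statements

*Proof of Theorem 1.2.* By Lemmas 7.1 and 7.2, the coefficients in (7.2) are $C^{1,1}_{\rm loc}$ up to $\rho=0$, and $\phi$ is locally Lipschitz. Extend these functions across $\rho=0$ with the same regularity. The metric (7.2) remains Lorentzian as long as $r>0$. ∎

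*Proof of Theorem 1.3.* By Lemma 7.1, $w$ is smooth along $\mathcal{CH}^+$. By continuity, it satisfies the first equation of (2.4) there.

On a short segment of $\{U=U_1,\ V\ge0\}$, we prescribe $\Omega^2=1$ and any smooth $\phi$ whose value and first derivative at $V=0$ agree with those from the past. We determine $r$ on this segment from (2.4), with matching values of $r$ and $\lambda$.

Together with $w|_{\mathcal{CH}^+}$, these are smooth characteristic data for the semilinear system (7.1), on both sides of $U=U_1$. The standard Picard iteration gives a smooth solution on $J\times[0,\delta_J]$, for every compact interval $J\subset(0,U_+)$ containing $U_1$. There is no restriction on the length of $J$, because the transport equation for $\partial_Vw$ is linear. The equations (2.4) propagate from the data as usual. By uniqueness, these solutions agree on overlaps.

The two one-sided limits of $\partial_Vw$ at $V=0$ solve the same linear ODE (7.1) in $U$, and they agree at $U=U_1$. They therefore agree along all of $\mathcal{CH}^+$. The glued function $w$ belongs to $\mathscr K$ across $\mathcal{CH}^+$. Lemma 7.2 and (7.2) give $g,F\in C^2$ and $\phi\in C^1$.

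The Einstein and Maxwell equations hold on both sides of $\mathcal{CH}^+$, and hence everywhere by continuity. The same is true of (2.3). Since $\phi\in C^1$, the equation $\Box_g\phi=0$ also holds in distributions. The free choice of $\phi$ on $\{U=U_1,\ V>0\}$ gives non-uniqueness.

Finally, $\partial_r\phi=\theta/(r\lambda)$ does not depend on the gauge. By Propositions 6.2 and 6.3, it equals $H+O(U)$ on $\mathcal{CH}^+$. ∎

*Proof of Theorem 1.4.* The vector field $X=\Omega^{-2}\partial_V$ is geodesic, and its integral curves reach $\mathcal{CH}^+$ in finite affine time. We have

$$X\phi=\frac\theta{r\Omega^2},\qquad\mathrm{Ric}(X,X)=2(X\phi)^2.$$

If $\operatorname{osc}[\Phi]>0$, then Theorem 1.1 and Proposition 6.3 show that $X\phi$ has no limit at $\mathcal{CH}^+$ on any of these curves.

The set of limit points of $X\phi$ along such a curve is connected, so it is a non-trivial interval. Hence $(X\phi)^2$ has no limit either. Because the affine length is finite, the derivatives of both functions are unbounded. If the geodesic could be continued in a $C^2$ extension, then $\mathrm{Ric}(X,X)$ would have a limit along it. ∎

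## Appendix A. Useful calculations

**Lemma A.1.** *Let $\omega$ be a smooth solution of $\partial_U\partial_V\omega+2(U-V)^{-2}\omega=S$ on $[0,U_0]\times[-1,V_1]$, where $V_1<0$. Assume that $\omega$ vanishes on $U=0$ and on $V=-1$. Then*

$$|\omega(U,V)|\le\int_0^U\!\!\int_{-1}^V|S|\,dV'dU'.$$

*Proof.* We use the classical Riemann function of this Euler–Poisson–Darboux equation. Put

$$s=U-V,\qquad s'=U'-V',\qquad q=\frac{(U-U')(V-V')}s.$$

Then $\partial_Uq=(V-V')(U'-V)/s^2$, and

$$\partial_U\partial_Vq+\frac{2q}{s^2}=\frac{U'+V'-2V}{s^2}+\frac{2(V-V')}{s^2}=\frac{s'}{s^2}.$$

So $\mathcal R=1-2q/s'$ solves the homogeneous equation in $(U,V)$, and it equals $1$ when $U=U'$ or $V=V'$. By uniqueness,

$$\omega(U,V)=\int_0^U\!\!\int_{-1}^V\mathcal R\,S(U',V')\,dV'dU'.$$

On the domain of integration, $0\le U-U'\le s$ and $0\le V-V'\le s'$. Hence $|\mathcal R|\le1$. ∎
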